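\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\D}{\mathrm D}
\newcommand{\sL}{\mathscr L}
\newcommand{\sC}{\mathscr C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pn}[2]{\|#1\|_{L^{#2}(\PP)}}
\allowdisplaybreaks

\title{\bf Degenerate SDE with H\"older Drift under H\"ormander's Condition:
the Critical Exponent for Strong Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
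\maketitle

\begin{abstract}
Existence and uniqueness of strong solutions are proved for degenerate stochastic differential equations with $\alpha$-H\"older drift under H\"ormander's condition, provided $\alpha>1-\frac1m$, where $m$ is the weight of the Lie brackets needed to span the space. If the noise alone generates the space, the drift is arbitrary. Otherwise the brackets are taken with the H\"older drift itself, in the sense of distributions. The exponent is optimal for every smooth H\"ormander system at every regular point: for each $\alpha<1-\frac1m$, a suitable $\alpha$-H\"older perturbation of the drift gives an equation with a unique weak solution and no strong solution. Moreover, without any bracket structure, an $L^2$-subelliptic estimate of order $\delta\le\frac12$ implies pathwise uniqueness from every initial point when $\alpha+\delta>1$, and the noise coefficient may be non-Lipschitz. The proofs use no Gaussian structure and no second order estimate of Zvonkin's transform.
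\end{abstract}

\section{Introduction}

An ordinary differential equation $\dot x=b_t(x)$ with H\"older continuous $b$ may have many solutions from one point. A non-degenerate Brownian noise removes this defect, as Zvonkin \cite{Zv} and Veretennikov \cite{Ve} showed, and the solutions then form a flow of diffeomorphisms \cite{FGP}. A degenerate noise has to reach the remaining directions through Lie brackets, and it regularizes less. The standard model is
\begin{equation}\label{kin}
\dd X^{(1)}_t=b^{(1)}_t(X_t)\dd t,\qquad \dd X^{(2)}_t=b^{(2)}_t(X_t)\dd t+\sigma_t(X_t)\dd W_t ,
\end{equation}
with $\sigma$ invertible and $\nn^{(2)}b^{(1)}$ of full rank. Chaudru de Raynal \cite{C} proved strong well-posedness when the drift is H\"older continuous of order larger than $\frac23$ in $x^{(1)}$. Wang and Zhang \cite{WZ}, who asked for minimal conditions on the coefficients, reached the H\"older--Dini modulus of order $\frac23$ and allowed non-Lipschitz $\sigma$. Sobolev versions are in \cite{FFPV,Zh}. For chains of such equations, Chaudru de Raynal, Honor\'e and Menozzi \cite{CHM} obtained the order $\frac{2j-2}{2j-1}$ in the $j$-th variable; see also \cite{LPP}, and \cite{CM} for weak solutions.

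In all these works the directions of the noise are constant and the drift is triangular, so that freezing the coefficients produces a Gaussian process. To our knowledge, no result of this kind is available under the general condition of H\"ormander \cite{Ho}, not even for the Brownian motion on the Heisenberg group. The optimality of the known exponents is recorded as open in \cite{Pa}. So we study the following problem: does every H\"ormander system regularize H\"older drifts, and which exponent does it need? The answer is positive, and the exponent is $1-\frac1m$, where $m$ is the weight of the brackets that span the space. For \eqref{kin} one has $m=3$.

Let $B_n$ be the ball of radius $n$ about $0$ in $\R^d$. For $\alpha\in(0,1)$, let $\sC^\alpha$ be the class of measurable functions $f$ on $[0,\infty)\times\R^d$ with $\sup_{t\le n}\|f_t\|_{C^\alpha(B_n)}<\infty$ for all $n$. Let $\sC^{\alpha-1}$ consist of the distributions $g_0+\dv g$ with $g_0,g\in\sC^\alpha$. For a $k$-dimensional Brownian motion $W$, consider the SDE on $\R^d$
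\begin{equation}\label{ito}
\dd X_t=b_t(X_t)\dd t+\sigma_t(X_t)\dd W_t,\qquad X_0=x,
\end{equation}
with generator $\sL_t=\frac12\tr(\sigma_t\sigma_t^*\nn^2)+b_t\cdot\nn$. The basic regularity assumption is the following.

\begin{enumerate}
\item[{\bf (A)}] $b,\sigma\in\sC^\alpha$. For each $n\in\N$ there is an increasing concave function $\rho_n$ on $[0,\infty)$, positive on $(0,\infty)$, with $\int_0^1\frac{\dd r}{\rho_n(r)}=\infty$ and
$$\|\sigma_t(x)-\sigma_t(y)\|^2\le\rho_n(|x-y|^2),\qquad t\le n,\ x,y\in B_n.$$
\end{enumerate}

To speak of brackets we also use the geometric form
\begin{equation}\label{geo}
\dd X_t=\hat b_t(X_t)\dd t+\sum_{i=1}^kV_i(X_t)\circ\dd M^i_t,\qquad \dd M_t=a_t(X_t)\dd W_t,\qquad X_0=x.
\end{equation}
Here $V_1,\dots,V_k$ are smooth vector fields, $(\hat b,a)$ satisfies {\bf (A)}, and the $k\times k$ matrix $a$ has a locally bounded inverse. This is \eqref{ito} with
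\begin{equation}\label{conv}
\sigma=(V_1,\dots,V_k)a,\qquad b=\hat b+\tfrac12\textstyle\sum_{i,j}(aa^*)_{ij}\nn_{V_i}V_j ,
\end{equation}
and these coefficients satisfy {\bf (A)}. For $a=\mathrm{Id}$ it is a Stratonovich equation, and for constant $V_i$ it contains \eqref{kin}.

The \emph{weight} $\|I\|$ of a word $I=(i_1,\dots,i_n)$ in the letters $0,\dots,k$ is its length plus the number of zeros in it. Thus the letter $0$ has weight $2$ and the others have weight $1$. For smooth $V_0,\dots,V_k$ and $[Y,Z]=\nn_YZ-\nn_ZY$, put
$$V_I=[V_{i_1},[\dots,[V_{i_{n-1}},V_{i_n}]]],\qquad E_j(x)=\operatorname{span}\{V_I(x):\ \|I\|\le j,\ i_n\ne0\}.$$
We say that $(V_0;V_1,\dots,V_k)$ satisfies \emph{H\"ormander's condition of weight $m$} if $E_m(x)=\R^d$ for all $x$. Throughout, $m\ge2$.

The main results are stated in the next four subsections.

\subsection{Strong solutions under a subelliptic estimate}

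The first result needs no smooth structure. Let $\delta\in(0,\frac12]$.

\begin{enumerate}
\item[{\bf (S)}] {\bf (Subellipticity)} For each $n\in\N$ there is $C_n$ such that, with norms in $L^2(\dd t\,\dd x)$ on the right,
$$\int_0^n\|v_t\|_{H^\delta}^2\dd t\le C_n\Big\{\|\sigma^*\nn v\|^2+\|v\|\,\|(\partial_t+\sL_t)v\|+\|v\|^2\Big\},\qquad v\in C_0^\infty((0,n)\times B_n).$$
\end{enumerate}

\begin{thm}\label{T1}
Assume {\bf (A)} and {\bf (S)} with $\alpha+\delta>1$.
\begin{enumerate}
\item[$(1)$] For every $x\in\R^d$, \eqref{ito} has a pathwise unique strong solution $X_t(x)$ up to the explosion time.
\item[$(2)$] Let $\sigma$ be locally Lipschitz in $x$, locally uniformly in $t$. For $T,R>0$ and $q\ge2$ there is $C$ such that
$$\E\sup_{t\le T\wedge\zeta}|X_t(x)-X_t(y)|^q\le C|x-y|^q,\qquad x,y\in B_R,$$
where $\zeta$ is the first time at which one of the two solutions leaves $B_R$.
\end{enumerate}
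\end{thm}

\begin{cor}\label{C1}
Suppose that the brackets of $V_1,\dots,V_k$ of length at most $m$ span $\R^d$ at every point. If $\alpha>1-\frac1m$, the assertions of Theorem \ref{T1} hold for \eqref{geo} with an arbitrary drift $\hat b\in\sC^\alpha$.
\end{cor}

\begin{proof}
For $\delta<\frac1m$ and $v\in C_0^\infty(B_n)$ one has $\|v\|_{H^\delta}\le C(\sum_i\|V_iv\|_{L^2}+\|v\|_{L^2})$, see \cite{Ho,RS}. This gives {\bf (S)}.
\end{proof}

\paragraph{Remark 1.1.} For $m\ge3$ the drift in Corollary \ref{C1} is not a lower order term. In a short time $t$ it moves the solution by $t$, while in some directions the noise moves it only by $t^{m/2}$.

\subsection{Strong solutions under H\"ormander's condition for H\"older drifts}

In \eqref{kin} the noise is propagated by the drift, which is itself singular. Iterated brackets with such a drift are meaningless. However, its bracket with one smooth field is a distribution, and this suffices to state H\"ormander's condition. Let $Y_1,\dots,Y_n$ be smooth vector fields that span $\R^d$ at every point, with integer weights $w_j$. We require $Y_j=V_j$ and $w_j=1$ for $j\le k$, and $2\le w_j\le m$ for $j>k$.

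\begin{enumerate}
\item[{\bf (H1)}] {\bf (Brackets)} For $1\le i\le k$ and $1\le j\le n$,
$$[Y_j,V_i]=\sum_{l:\,w_l\le w_j+1}(c_i)_{lj}Y_l,\qquad [Y_j,\hat b_t]=\sum_{l:\,w_l\le w_j+2}(c_0)_{lj}Y_l .$$
The matrices $c_1,\dots,c_k$ are smooth. The entry $(c_0)_{lj}$ is continuous in $(t,x)$ if $w_l=w_j+2$, and belongs to $\sC^{\alpha-1}$ if $w_l<w_j+2$. Entries that do not appear in the sums are zero.
\item[{\bf (H2)}] {\bf (Rank)} Put $(A_i)_{lj}=(c_i)_{lj}1_{\{w_l=w_j+\|i\|\}}$ for $0\le i\le k$. At each $(t,x)$, no proper subspace of $\R^n$ contains the basis vectors $e_1,\dots,e_k$ and is invariant under $A_0,\dots,A_k$.
\end{enumerate}

\begin{thm}\label{T2}
Assume {\bf (H1)} and {\bf (H2)}, and let $a$ be continuous in $(t,x)$. If $\alpha>1-\frac1m$, the assertions of Theorem \ref{T1} hold for \eqref{geo}.
\end{thm}

We give two consequences. The first concerns all smooth H\"ormander systems.

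\begin{cor}\label{C2}
Let the smooth fields $(V_0;V_1,\dots,V_k)$ satisfy H\"ormander's condition of weight $m$, and let $h^1,\dots,h^k\in\sC^\alpha$ with $\alpha>1-\frac1m$. Then the assertions of Theorem \ref{T1} hold for
\begin{equation}\label{hor}
\dd X_t=\Big(V_0+\sum_{i=1}^kh_t^iV_i\Big)(X_t)\dd t+\sum_{i=1}^kV_i(X_t)\circ\dd W_t^i .
\end{equation}
\end{cor}

\begin{proof}
Take as $Y_j$ all the $V_I$ with $\|I\|\le m$ and non-zero last letter, indexed by the words $I$ and with weights $\|I\|$. If $\|i\|+\|I\|\le m$, write $[V_I,V_i]=-V_{(i,I)}$. Otherwise write this bracket as any smooth combination of the $Y_j$. The term $[V_I,h^iV_i]=(V_Ih^i)V_i+h^i[V_I,V_i]$ has coefficients in $\sC^{\alpha-1}$ and weights at most $\|I\|+1$. So {\bf (H1)} holds, and $A_ie_I=-e_{(i,I)}$ whenever $\|i\|+\|I\|\le m$. This gives {\bf (H2)}.
\end{proof}

\begin{cor}\label{C3}
On $\R^{d_1}\times\dots\times\R^{d_N}$, $N\ge2$, consider the chain
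$$\dd X^{(1)}_t=b_t^{(1)}(X_t)\dd t+a_t(X_t)\dd W_t,\qquad \dd X_t^{(j)}=b_t^{(j)}(X_t^{(j-1)},\dots,X_t^{(N)})\dd t,\quad 2\le j\le N.$$
Let $(b,a)$ satisfy {\bf (A)} with $\alpha>\frac{2N-2}{2N-1}$. If $a$ and the matrices $\nn^{(j-1)}b^{(j)}$ are surjective and continuous in $(t,x)$, the assertions of Theorem \ref{T1} hold.
\end{cor}

\begin{proof}
Give the coordinate fields of $\R^{d_j}$ the weight $2j-1$. Then $A_0$ consists of the blocks $\nn^{(j-1)}b^{(j)}$, and Theorem \ref{T2} applies with $m=2N-1$.
\end{proof}

\paragraph{Remark 1.2.} In Corollary \ref{C3} no Dini or H\"older modulus of $\nn^{(j-1)}b^{(j)}$ is needed. On the other hand, it does not contain the results of \cite{WZ,CHM}. These allow smaller exponents in the variables close to the noise and do not ask for continuity in time, and \cite{WZ} includes the H\"older--Dini endpoint.

\subsection{Flows of diffeomorphisms}

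To avoid conditions at infinity, we state the next result on the torus.

\begin{thm}\label{T3}
In the situation of Theorem \ref{T1} or Theorem \ref{T2}, let the coefficients of the equation be $\mathbb Z^d$-periodic in $x$. Suppose that $\nn\sigma$, respectively $\nn a$, belongs to $\sC^{\gamma}$ for some $\gamma>0$. Then the solution has a version such that, almost surely, $X_t(\cdot)$ is a $C^1$-diffeomorphism for all $t\ge0$, and
$$\E\sup_{t\le T}\|\nn X_t\|_\infty^q<\infty,\qquad T>0,\ q\ge1.$$
\end{thm}

\subsection{Optimality of the exponent}

We call $x_0$ a \emph{regular point of weight $m$} if the dimensions of $E_1,\dots,E_m$ are constant near $x_0$ and $E_{m-1}(x_0)\ne E_m(x_0)=\R^d$. Under H\"ormander's condition, these dimensions are locally constant on an open dense set.

\begin{thm}\label{T4}
Let $V_0,\dots,V_k\in C_b^\infty$ and let $x_0$ be a regular point of weight $m\ge2$. For every $\alpha\in(0,1-\frac1m)$ there are measurable $h^i$ with $\sup_t\|h^i_t\|_{C^\alpha(\R^d)}\le1$ such that \eqref{hor} with $X_0=x_0$ has a unique weak solution, pathwise uniqueness fails, and there is no strong solution.
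\end{thm}

\paragraph{Remark 1.3.} (1) The two solutions can be made to separate before they leave a prescribed neighbourhood of $x_0$, so the boundedness of the fields is immaterial.

(2) If H\"ormander's condition of weight $m$ holds and there is a regular point of weight $m$, then $1-\frac1m$ is the critical exponent in Corollary \ref{C2}. With $V_0=0$, the same is true in Corollary \ref{C1}. Applied to the first $j\ge2$ equations of a linear chain, Theorem \ref{T4} shows that the exponent $\frac{2j-2}{2j-1}$ of \cite{CHM} cannot be lowered.

(3) We do not treat the endpoint $\alpha=1-\frac1m$. Nor do we determine the critical exponent when the largest weight occurs only at non-regular points.

\paragraph{Example 1.1.} On the Heisenberg group, $V_1=\partial_1-\frac12x_2\partial_3$ and $V_2=\partial_2+\frac12x_1\partial_3$. The equation $\dd X=\hat b_t(X)\dd t+\sum_iV_i(X)\circ\dd W^i$ is strongly well-posed for all $\hat b\in\sC^\alpha$ if $\alpha>\frac12$. This is false for every $\alpha<\frac12$.

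\paragraph{Example 1.2.} A particle that swims with unit speed in a planar current $c$ is described by
$$\dd x_t=\{c_t(x_t)+(\cos\varphi_t,\sin\varphi_t)\}\dd t,\qquad \dd\varphi_t=h_t(x_t,\varphi_t)\dd t+\dd W_t .$$
This has the form \eqref{kin}, but the noise is scalar and the full rank condition fails. Conditions {\bf (H1)} and {\bf (H2)} hold with the fields $\partial_\varphi$, $(-\sin\varphi,\cos\varphi)\cdot\nn_x$, $(\cos\varphi,\sin\varphi)\cdot\nn_x$ and the weights $1,3,4$. So the equation is strongly well-posed for all $c,h\in\sC^\alpha$ if $\alpha>\frac34$, and by Theorem \ref{T4} this is false for $\alpha<\frac34$.

\medskip

The exponent has a simple explanation. The noise forgets a displacement of size $\ell$ in time $\ell^{2/m}$. The part of the drift that oscillates on the scale $\ell$ has a gradient of size $\ell^{\alpha-1}$. Its effects on successive intervals of length $\ell^{2/m}$ add up like a random walk, to a total of $\ell^{\alpha-1+1/m}$. This agrees with the condition $\alpha>1-\frac1{2H}$ of \cite{CG,Ge} for additive fractional noise, with $H=\frac m2$.

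Section 2 contains a martingale inequality that replaces the second order estimate of Zvonkin's transform, short time estimates, and two geometric lemmas. In Section 3 we show that the loss of memory, in a qualitative and integrated form, already implies a $C^1$-estimate for the Kolmogorov equation. The theorems are proved in Section 4. Several ideas are borrowed. Comparison with a simpler process on a short interval goes back to \cite{FP}, and Besov spaces of large integrability were used for dominant drifts in \cite{CZZ}. The martingale inequality is in the spirit of \cite{KV,Le}. Lemma \ref{LH} combines the approximate integration by parts of Hairer and Mattingly \cite{HM} with Bismut's zero--one argument \cite{Bi}. A random drift that separates two solutions scale by scale was introduced, for additive noise, by Hess-Childs and Rowan \cite{HR}. Here it has to be adapted to the control geometry and to act only along the noise.

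\section{Preparations}

We write $f\preceq g$ if $f\le Cg$ with $C$ independent of the small parameters, and $f\asymp g$ if also $g\preceq f$. The norm of $L^p(\R^d)$ is $\|\cdot\|_p$. We put $\D_yf=f(\cdot+y)-f$, and $S_\ell$ is the convolution in $x$ with a standard mollifier supported in $B_\ell$. For a process $\xi$, let $\xi_t^*=\sup_{s\le t}|\xi_s|$.

\subsection{A martingale inequality}

\begin{lem}\label{Lmart}
Let $w,\xi$ be continuous adapted processes and $A_t=\int_0^t\dot A_s\dd s$. Suppose that $w+A$ is a local martingale, and that $|w|\le G\xi$ and $|\dot A|\le F\xi$ for constants $F,G$. Then for $q\ge2$,
$$\pn{A_t^*}{q}\le C_q\bigg\{G\pn{\xi_t^*}{q}+\sqrt{FG}\Big(\int_0^t\pn{\xi_s}{q}^2\dd s\Big)^{1/2}\bigg\}.$$
\end{lem}

\begin{proof}
Let $N=w-w_0+A$. By localization we may assume that $N$ is bounded. It\^o's formula gives
$$\langle N\rangle_t=w_t^2-w_0^2+2\int_0^tw_s\dot A_s\dd s-2\int_0^tw_s\dd N_s.$$
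So, by the Burkholder--Davis--Gundy (BDG) inequality, $z=\pn{\langle N\rangle_t^{1/2}}{q}$ satisfies
$$z^2\le G^2\pn{\xi_t^*}{q}^2+2FG\int_0^t\pn{\xi_s}{q}^2\dd s+C_qG\pn{\xi_t^*}{q}\,z .$$
This bounds $z$. We conclude by $A^*_t\le N^*_t+2G\xi_t^*$ and the BDG inequality.
\end{proof}

\subsection{Short time estimates for regularized equations}

In this subsection $\alpha\in(\frac12,1)$, and $b_t,\sigma_t$ are bounded in $C^\alpha(\R^d)$ uniformly in $t\le T$. Let $\ell\in(0,1]$. For \eqref{ito} we put $b^\ell=S_\ell b$ and $\sigma^\ell=S_\ell\sigma$. In the setting of Theorem \ref{T2} we instead put $\hat b^\ell=S_\ell\hat b$, $a^\ell=S_\ell a$, and define $b^\ell,\sigma^\ell$ by \eqref{conv}; then $\hat b,a$ are assumed bounded in $C^\alpha(\R^d)$ and $V_i\in C_b^\infty$. In both cases
\begin{equation}\label{reg}
\|b^\ell-b\|_\infty+\|\sigma^\ell-\sigma\|_\infty\preceq\ell^\alpha,\qquad \|\nn^jb^\ell\|_\infty+\|\nn^j\sigma^\ell\|_\infty\le C_j\ell^{\alpha-j},\quad j\ge1 .
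\end{equation}
Let $\tilde W$ be an independent $d$-dimensional Brownian motion and $\eps\in[0,1]$. Let $X^{\ell,\eps}_{s,t}(x)$ solve
$$\dd X_t=b^\ell_t(X_t)\dd t+\sigma^\ell_t(X_t)\dd W_t+\sqrt\eps\,\dd\tilde W_t,\qquad X_s=x.$$
Its transition operators are $P^{\ell,\eps}_{s,t}$ and its generator is $\sL^\ell_t+\frac\eps2\Delta$.

\begin{lem}\label{Lshort}
Let $0\le s<t\le T$ with $t-s\le\ell^{2-2\alpha}$, and let $q\ge2$. Write $X_r=X^{\ell,\eps}_{s,r}(x)$ and $P=P^{\ell,\eps}_{s,t}$.
\begin{enumerate}
\item[$(1)$] $\pn{\sup_{r\in[s,t]}|X_r-x|}{q}\preceq\sqrt{t-s}$ and $\pn{\nn X_t-\mathrm{Id}}{q}\preceq\ell^{\alpha-1}\sqrt{t-s}$.
\item[$(2)$] Let $Z$ be an It\^o process driven by $(W,\tilde W)$ with $Z_s=x$. Suppose that, up to a stopping time $\zeta$, its coefficients differ from $b^\ell_r(Z_r)$, $\sigma^\ell_r(Z_r)$, $\sqrt\eps\,\mathrm{Id}$ by $O(\ell^\alpha)$. Then $\pn{\sup_{s\le r\le t\wedge\zeta}|Z_r-X_r|}{q}\preceq\ell^\alpha\sqrt{t-s}$.
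\item[$(3)$] Let $g\in C_0^\infty(\R^d)$ and $u_r=P^{\ell,\eps}_{r,t}g$. For $j=0,1$,
$$\|\nn^ju_s\|_2^2+\int_s^t\Big(\|(\sigma_r^\ell)^*\nn\nn^ju_r\|_2^2+\eps\|\nn^{j+1}u_r\|_2^2\Big)\dd r\preceq\|\nn^jg\|_2^2 .$$
Moreover, $\|\nn^2u_s\|_2\preceq\|\nn^2g\|_2+\ell^{-1}\|\nn g\|_2$.
\item[$(4)$] $|\nn Pg|^2\preceq P|\nn g|^2$. Also $\|Pg\|_p\preceq\|g\|_p$ for $p\ge2$, and $\|\nn Pg\|_p\preceq\|\nn g\|_p$ for $p\ge4$.
\end{enumerate}
\end{lem}

\begin{proof}
The coefficients have Lipschitz constant $O(\ell^{\alpha-1})$, and $\ell^{2\alpha-2}(t-s)\le1$. So (1) and (2) follow from the BDG and Gronwall inequalities.

For a smooth vector field $Z$ one has $Z^iZ^j\partial_{ij}=Z^2-\nn_ZZ$ and $\dv(\nn_ZZ)=\tr((\nn Z)^2)+Z\dv Z$. Integration by parts gives
$$\int v\,Z^iZ^j\partial_{ij}v=-\|Zv\|_2^2-2\int v\,(Zv)\dv Z+\frac12\int v^2\big\{\tr((\nn Z)^2)-(\dv Z)^2\big\}.$$
Apply this to the columns of $\sigma^\ell$ and write $\Sigma=(\sigma^\ell)^*\nn$. By \eqref{reg},
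\begin{equation}\label{en}
2\int v\sL^\ell v\le-\tfrac12\|\Sigma v\|_2^2+C\ell^{2\alpha-2}\|v\|_2^2 .
\end{equation}
By \eqref{reg} we also have
\begin{align*}
|[\nn,\sL^\ell]u|&\preceq\ell^{\alpha-1}(|\nn u|+|\Sigma\nn u|),\\
|[\nn^2,\sL^\ell]u|&\preceq\ell^{2\alpha-2}|\nn^2u|+\ell^{\alpha-1}|\Sigma\nn^2u|+\ell^{\alpha-2}(|\nn u|+|\Sigma\nn u|).
\end{align*}
The function $u$ is smooth and rapidly decreasing in $x$, and $(\partial_r+\sL_r^\ell+\frac\eps2\Delta)u=0$. Differentiate this equation $j=0,1,2$ times and apply \eqref{en} to $v=\nn^ju$. Young's and Gronwall's inequalities give (3); for $j=2$ we use the bound already obtained for $j=1$.

The first assertion of (4) follows from (1). The second follows by interpolating (3) with $\|Pg\|_\infty\le\|g\|_\infty$. The third follows from the first two.
\end{proof}

\subsection{H\"ormander systems near a regular point}\label{Sgeo}

This subsection is used only for Theorem \ref{T4}, whose assumptions we adopt. Near $x_0$, choose a frame $Y_1,\dots,Y_d$ of brackets $V_I$, with weights $w_1\le\dots\le w_d=m$, such that $\{Y_j:w_j\le l\}$ spans $E_l$ for each $l$. After relabelling $V_1,\dots,V_k$, the word of $Y_d$ ends with the letter $1$. Let $\omega$ be a smooth compactly supported $1$-form that equals the last element of the dual frame near $x_0$. There, $\omega(Y_d)=1$ and $\omega$ vanishes on $E_{m-1}$; in particular $\omega(V_1)=0$. Let $\cO$ be a sufficiently small ball about $x_0$. Let $\sL^0=V_0+\frac12\sum_{i\ge1}V_i^2$, and let $\Phi_t$ be the flow of \eqref{hor} with all $h^i=0$.

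The first lemma gives functions that oscillate on the Euclidean scale $\ell$, but vary along the diffusion only on the time scale $\ell^{2/m}$.

\begin{lem}\label{Lbump}
For small $\ell>0$ there is a random function $\psi\in C_0^\infty(\R^{1+d})$, taking finitely many values, such that $\E\psi=0$,
\begin{equation}\label{psi1}
|\psi|+\ell|\nn\psi|+\ell^{1/m}\textstyle\sum_{i\ge1}|V_i\psi|+\ell^{2/m}|(\partial_t+\sL^0)\psi|\preceq1,
\end{equation}
and $\E|\psi(t,x)-\psi(t,y)|^2\ge1$ whenever $t\in[0,1]$ and
\begin{equation}\label{psi2}
x\in\cO,\qquad|\omega_x(y-x)|\ge\ell/2,\qquad|y-x|\le\ell^{2/3}.
\end{equation}
\end{lem}

\begin{proof}
Add $Y_0=\partial_t+V_0$ to the frame, with $w_0=2$. By Jacobi's identity, $[Y_i,Y_j]$ is a smooth combination of the $Y_l$ with $w_l\le w_i+w_j$. For nearby space-time points with $z'=\exp(\sum_ju_jY_j)z$, put $\mathbf d(z,z')=\max_j|u_j|^{1/w_j}$. This function is symmetric, and its balls of radius $r$ have volume $\asymp r^{w_0+\dots+w_d}$.

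We use the scaling maps $\Xi_{z,r}(u)=\exp(\sum_jr^{w_j}u_jY_j)z$, $u\in[-2,2]^{1+d}$, of \cite{NSW}. The pull-backs of the fields $r^{w_j}Y_j$ under $\Xi_{z,r}$ are bounded in $C^2$, uniformly in $z$ and small $r$. Indeed, the structure functions of the frame $(r^{w_j}Y_j)$ are bounded with all their derivatives. In this frame the differential of $\Xi_{z,r}$ is $\int_0^1\mathcal T_{s,1}\dd s$, where $\mathcal T$ is the propagator, along $s\mapsto\Xi_{z,r}(su)$, of the linear ODE with matrix $\sum_iu_i[\,\cdot\,,r^{w_i}Y_i]$. This matrix is strictly triangular up to $O(r)$. So the differential is bounded in $C^2$ and has determinant $1+O(r)$, which proves the claim. In particular, there is $c>0$ such that $\mathbf d(z,z')\vee\mathbf d(z',z'')\le cr$ implies $\mathbf d(z,z'')\le r$. Thus $\mathbf d$ is a quasi-distance.

Let $r=c_1\ell^{1/m}$, and let $\mathcal Z$ be a maximal $r$-separated subset of $[0,1]\times\bar\cO$. Take $\chi\in C_0^\infty((-2,2)^{1+d})$ equal to $1$ on $[-1,1]^{1+d}$. With independent symmetric signs $\eps_z$, put
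$$\psi=\sum_{z\in\mathcal Z}\eps_z\,\chi\circ\Xi_{z,r}^{-1}.$$
By the volume bound, the supports of the terms have bounded overlap. The bound on the pull-backs then gives \eqref{psi1}. Under \eqref{psi2}, the last exponential coordinate of $(t,y)$ at $(t,x)$ is $\omega_x(y-x)+O(\ell^{4/3})$, so $\mathbf d((t,x),(t,y))\ge(\ell/4)^{1/m}$. If $c_1$ is small, some $\chi\circ\Xi_{z,r}^{-1}$ therefore equals $1$ at $(t,x)$ and $0$ at $(t,y)$. This gives the lower bound.
\end{proof}

The second lemma says that the flow turns the direction $V_1$ out of $E_{m-1}$.

\begin{lem}\label{Lrot}
For $x\in\cO$ and $t\in(0,1]$,
$$\PP\big(|\omega_{\Phi_t(x)}(\nn\Phi_t(x)V_1(x))|\le t^m\big)\preceq t^{1/(4m)}.$$
\end{lem}

\begin{proof}
The random variable is $(\Phi_t^*\omega)(V_1)(x)$. Let $W^0_t=t$, let $W^I_t$ be the iterated Stratonovich integrals, and let $\mathcal L_I=\mathcal L_{V_{i_1}}\cdots\mathcal L_{V_{i_n}}$ be the iterated Lie derivatives. The stochastic Taylor formula gives
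$$(\Phi_t^*\omega)(V_1)(x)=\sum_{\|I\|\le m-1}(\mathcal L_I\omega)(V_1)(x)\,W_t^I+R_t,\qquad\pn{R_t}{2}\preceq t^{m/2}.$$
We use $(\mathcal L_V\omega')(Z)=V(\omega'(Z))-\omega'([V,Z])$ and induction on the length $n$ of $I$. Near $x_0$, the form $\mathcal L_I\omega$ vanishes on $E_{m-1-\|I\|}$, and on a section $Z$ of $E_{m-\|I\|}$ it equals $(-1)^n\omega([V_{i_n},\dots,[V_{i_1},Z]])$. So only the words with $\|I\|=m-1$ contribute. By the choice of $Y_d$, one of them has coefficient $\pm1$. By scaling, the sum has the law of $t^{(m-1)/2}\mathcal P_x$, where $\mathcal P_x$ is its value at $t=1$.

The variables $W_1^I$ of a fixed weight are linearly independent. Indeed, by scaling, a linear relation holds at all times. Separating the martingale and the bounded variation parts then removes the last letter, and induction applies. Hence $\inf_{x\in\cO}\pn{\mathcal P_x}{2}>0$.

A polynomial $\mathcal P\neq0$ of degree at most $m$ in Gaussian variables satisfies $\PP(|\mathcal P|\le\eta\pn{\mathcal P}{2})\le C_m\eta^{1/m}$ in every dimension \cite{CW}. By approximation this holds for $\mathcal P_x$. So the probability in question is at most
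$$\PP(|\mathcal P_x|\le2t^{1/4})+\PP(|R_t|>t^{(m-1)/2+1/4})\preceq t^{1/(4m)}.$$
\end{proof}

\section{Estimates for degenerate parabolic equations}

In this section we assume the hypotheses of Theorem \ref{T1} or of Theorem \ref{T2}. In the second case we put $\delta=\frac1m$. Thus $1-\alpha<\delta\le\frac12$ in both cases. Fix $T,R>0$, and multiply all coefficients and vector fields by a smooth cut-off function equal to $1$ on $B_{R+10}$. Then Lemma \ref{Lshort} applies, and the hypotheses remain valid on $B_{R+10}$. We also fix
\begin{equation}\label{par}
1-\alpha<\theta<\theta_1<\delta,\qquad 1-2\theta<\beta<2\alpha-1 .
\end{equation}

\subsection{Loss of memory at small scales}

The hypotheses {\bf (S)} and {\bf (H1)}--{\bf (H2)} are used only to prove the following property.

\begin{enumerate}
\item[{\bf (M)}] Let $\tau=\ell^{2\theta_1}$. For every $K\ge1$,
$$\lim_{\ell\to0}\ \sup_{t\le T-\tau,\ |y|\le\ell}\big\|1_{B_{R+4}}\D_yP^{\ell,0}_{t,t+\tau}S_{\ell/K}\big\|_{L^4\to L^4}=0 .$$
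\end{enumerate}

\begin{lem}\label{LS}
Under the hypotheses of Theorem \ref{T1}, {\bf (M)} holds.
\end{lem}

\begin{proof}
The operator has norm at most $2$ on $L^\infty$, so by interpolation it suffices to treat $L^2$. Let $g\in C_0^\infty$ with $\|g\|_2=1$, and let $u_s=P^{\ell,0}_{s,t+\tau}S_{\ell/K}g$. Constants may depend on $K$. Write $\|\cdot\|$ for the norm of $L^2([t,t+\tau]\times\R^d)$. By Lemma \ref{Lshort}(3),
\begin{equation}\label{ub}
\ell^j\|\nn^ju_s\|_2\preceq1\quad(j\le2),\qquad\|(\sigma^\ell)^*\nn u\|+\ell\|(\sigma^\ell)^*\nn\nn u\|\preceq1 .
\end{equation}
Since $\ell^{\alpha-1}\le\tau^{-1/2}$, this and \eqref{reg} give $\|\sigma^*\nn u\|\preceq1$ and
$$\|(\sL-\sL^\ell)u\|\preceq\ell^\alpha\|\nn u\|+\ell^\alpha\|(\sigma^\ell)^*\nn\nn u\|+\ell^{2\alpha}\|\nn^2u\|\preceq\tau^{-1/2}.$$
Take $\chi\in C_0^\infty(B_{R+6})$ equal to $1$ on $B_{R+5}$, and $\varphi\in C_0^\infty(0,1)$ equal to $1$ on $[\frac13,\frac23]$. Then $v_s=\varphi(\frac{s-t}\tau)\chi u_s$ satisfies
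$$\|v\|\preceq\tau^{1/2},\qquad\|\sigma^*\nn v\|\preceq1,\qquad\|(\partial_s+\sL_s)v\|\preceq\tau^{-1/2}.$$
By mollification in time, {\bf (S)} applies to $v$. Hence $\|\chi u_s\|_{H^\delta}\preceq\tau^{-1/2}=\ell^{-\theta_1}$ for some $s\in[t,t+\tau]$.

Fix $\mu\in(\theta_1/\delta,1)$, and write $\chi u_s=g_1+g_2$ with $g_1=S_{\ell^\mu}(\chi u_s)$. Then $\|\nn g_1\|_2\preceq\ell^{-\mu}$ and $\|g_2\|_2\preceq\ell^{\mu\delta-\theta_1}$. By \eqref{ub}, $\|[\sL^\ell,\chi]u\|\preceq1$. So Duhamel's formula gives $\|\chi u_t-P^{\ell,0}_{t,s}(\chi u_s)\|_2\preceq\tau^{1/2}$. Using Lemma \ref{Lshort}(3) again, we obtain
$$\|\D_y(\chi u_t)\|_2\preceq\ell^{1-\mu}+\ell^{\mu\delta-\theta_1}+\tau^{1/2}\to0.$$
\end{proof}

\begin{lem}\label{LH}
Under the hypotheses of Theorem \ref{T2}, {\bf (M)} holds.
\end{lem}

\begin{proof}
Fix $\theta_2\in(\theta_1,\frac1m)$. Cut $[t,t+\tau]$ into $N=\lceil\ell^{2\theta_1-2\theta_2}\rceil$ intervals of common length $r^2$. Then $r\asymp\ell^{\theta_2}$, and as $\ell\to0$,
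\begin{equation}\label{rl}
r\ell^{\alpha-1}\to0,\qquad\ell r^{-m}\to0 .
\end{equation}
Put $\hat\nn g=(r^{w_j}Y_jg)_{j\le n}$ and $\phi(x)=(1+\operatorname{dist}(x,B_{R+5})/r)^{-1/\theta_2}$. We claim that for small $\ell$, every $P=P^{\ell,0}_{s,s+r^2}$ with $s+r^2\le T$ satisfies
\begin{equation}\label{one}
\phi^2|\hat\nn Pg|^2\le\tfrac12P(\phi^2|\hat\nn g|^2)+CP(g^2+\ell^2|\nn g|^2)\quad\text{on }\R^d.
\end{equation}
Outside $B_{R+6}$ this follows from $\phi\preceq\ell$ and Lemma \ref{Lshort}(4). So fix $x\in B_{R+6}$, and let $X=X^{\ell,0}_{s,\cdot}(x)$. Let $\Omega_0$ be the event that $X$ stays in $B_{R+7}$ during $[s,s+r^2]$. Then $\PP(\Omega_0^c)\preceq\ell^4$.

\smallskip\noindent{\bf (1)} \emph{The linearized equation.} If $c\in\sC^{\alpha-1}$ and $f$ is smooth, then locally
$$|S_\ell c|\preceq\ell^{\alpha-1},\qquad|S_\ell(fc)-fS_\ell c|\preceq\ell^\alpha .$$
For the second bound, note that at a point $z$ one tests $c$ against $f-f(z)$ times the mollifier, and that this is $\ell$ times a normalized bump function of scale $\ell$. The second bound is also true for continuous $c$. Apply it to both sides of the second identity in {\bf (H1)}. Since the $Y_l$ span $\R^d$, we get on $B_{R+8}$
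$$[Y_j,\hat b^\ell]=\textstyle\sum_l(c_0^\ell)_{lj}Y_l,\qquad c_0^\ell=S_\ell c_0+O(\ell^\alpha).$$
Multiply $c_0^\ell,c_1,\dots,c_k$ by a function in $C_0^\infty(B_{R+8})$ equal to $1$ on $B_{R+7}$.

We sum over $i=1,\dots,k$. The derivative $\xi$ of the flow in a given direction solves
$$\dd\xi=\nn_\xi\hat b^\ell\,\dd t+\nn_\xi V_i\circ\dd M^i+V_i\circ\dd\tilde M^i,\qquad\dd M=a^\ell\dd W,\quad\dd\tilde M=(\nn_\xi a^\ell)\dd W,$$
with all coefficients evaluated along $X$. Let $Y$ be the matrix with columns $Y_j$, and let $\iota:\R^k\to\R^n$ be the inclusion of the first $k$ coordinates. Consider the linear equation on $\R^n$
\begin{equation}\label{eta}
\dd\eta=c_0^\ell\eta\,\dd t+c_i\eta\circ\dd M^i+\iota(\nn_{Y\eta}a^\ell)\dd W .
\end{equation}
By {\bf (H1)} and the product rule, $\xi=Y(X)\eta$ solves the equation for $\xi$ as long as $X$ stays in $B_{R+7}$. So on $\Omega_0$ the derivative flow is represented by the propagator $\Psi$ of \eqref{eta}.

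\smallskip\noindent{\bf (2)} \emph{Rescaling.} Let $\Lambda=\operatorname{diag}(r^{w_j})$. For $0\le u\le u'\le1$, put
$$\hat W_u=(W_{s+r^2u}-W_s)/r,\qquad\hat\Psi_{u,u'}=\Lambda^{-1}\Psi_{s+r^2u,s+r^2u'}\Lambda .$$
This change of variables multiplies $(c_i)_{lj}$ by $r^{\|i\|+w_j-w_l}$. The entries that form the $A_i$ are unchanged. The other entries of $c_1,\dots,c_k$ become $O(r)$. The other entries of $S_\ell c_0$, and the coefficient of the last term in \eqref{eta}, become $O(r\ell^{\alpha-1})$. The error $O(\ell^\alpha)$ becomes $O(r^{3-m}\ell^\alpha)$. The It\^o corrections consist of products of the rescaled noise coefficients, and of derivatives of $c_1,\dots,c_k$, which contribute $O(r)$. By \eqref{rl}, all these errors tend to $0$.

Freeze $A_i$ and $a$ at $(s,x)$, and let $\Gamma$ be the propagator of
$$\dd\eta=A_0\eta\,\dd u+A_i\eta\circ\dd(a\hat W)^i .$$
Since $A_i$ and $a$ are uniformly continuous on compact sets, Gronwall's inequality gives $\pn{\hat\Psi_{u,1}-\Gamma_{u,1}}{q}\to0$ for every $q$, uniformly in $u,s,x$.

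\smallskip\noindent{\bf (3)} \emph{Control of the limit system.} The matrix $\mathcal C=\int_0^1\Gamma_{0,u}^{-1}\iota a(\Gamma_{0,u}^{-1}\iota a)^*\dd u$ is a.s. invertible. To see this, let $\mathcal V_u$ be the span of $\{\Gamma_{0,v}^{-1}e_i:v\le u,\ i\le k\}$, so that $\mathcal V_1$ is the range of $\mathcal C$. By Blumenthal's law, $\mathcal V=\bigcap_{u>0}\mathcal V_u$ is deterministic, and $\mathcal V_u=\mathcal V$ up to a positive stopping time. Consider the vectors $e$ such that a.s. $\Gamma_{0,u}^{-1}e\in\mathcal V$ up to that time. They form a subspace of $\mathcal V$ that contains $e_1,\dots,e_k$. Since $a$ is invertible, the martingale part of $\Gamma_{0,u}^{-1}e$ shows that this subspace is invariant under $A_1,\dots,A_k$. The drift part then shows invariance under $A_0$. By {\bf (H2)}, $\mathcal V=\R^n$.

Fix $\eta_0>0$. For each $j\le n$ there is a bounded smooth cylindrical process $h^j$ on $[0,1]$, a functional of $\hat W$ that need not be adapted, such that
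\begin{equation}\label{ctl}
\Big\|\Gamma_{0,1}e_j-\int_0^1\Gamma_{u,1}\iota a\,h^j_u\dd u\Big\|_{L^4(\PP)}<\eta_0 .
\end{equation}
Indeed, $h_u=(\Gamma_{0,u}^{-1}\iota a)^*\mathcal C^{-1}e_j$ makes the left side vanish. Replace it by $0$ on the event where its $L^2[0,1]$-norm exceeds a large constant, and then approximate in $L^8(\PP;L^2[0,1])$. Inequality \eqref{ctl} is an open condition on $(A_0,\dots,A_k,a)$, and these parameters range over a compact set. So finitely many functionals $h^j$ serve for all $(s,x)$.

\smallskip\noindent{\bf (4)} \emph{Integration by parts.} Write $\bar X=X_{s+r^2}$. Let $\mathcal D_{h^j}\bar X$ be its Malliavin derivative with respect to $\hat W$, paired with $h^j$, and let $\mathcal D^*h^j$ be the Skorokhod integral \cite{Nu}. Then
$$r^{w_j}Y_jPg(x)=\E[g(\bar X)\mathcal D^*h^j]+\E[\nn g(\bar X)\cdot\mathcal R_j],\qquad\mathcal R_j=r^{w_j}\nn_{Y_j}\bar X-\mathcal D_{h^j}\bar X .$$
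The first term is at most $C(Pg^2)^{1/2}$ in absolute value. Since $\pn{\mathcal R_j}{4}\le C$, the contribution of $\Omega_0^c$ to the second term is at most $C\ell(P|\nn g|^2)^{1/2}$. On $\Omega_0$, step (1) and the identity $r\sigma^\ell=Y\Lambda\iota a^\ell$ give
$$\nn g(\bar X)\cdot\mathcal R_j=\hat\nn g(\bar X)\cdot\Big(\hat\Psi_{0,1}e_j-\int_0^1\hat\Psi_{u,1}\,\iota\,a^\ell_{s+r^2u}(X_{s+r^2u})\,h_u^j\dd u\Big).$$
For small $\ell$, the last factor has $L^4(\PP)$-norm at most $2\eta_0$, by step (2) and \eqref{ctl}. Moreover, the ratio $\phi(x)/\phi(\bar X)\le(1+|\bar X-x|/r)^{1/\theta_2}$ is bounded in $L^4(\PP)$ independently of $\eta_0$. Choosing $\eta_0$ small and using H\"older's inequality, we obtain \eqref{one}.

\smallskip\noindent{\bf (5)} Iterate \eqref{one} over the $N$ intervals. By Jensen's inequality, Lemma \ref{Lshort}(4) and $2^{-N}\le\ell^2$,
$$r^{2m}|\nn P^{\ell,0}_{t,t+\tau}g|^2\preceq|\hat\nn P^{\ell,0}_{t,t+\tau}g|^2\preceq P^{\ell,0}_{t,t+\tau}(g^2+\ell^2|\nn g|^2)\quad\text{on }B_{R+5}.$$
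Since $P^{\ell,0}_{t,t+\tau}$ is bounded on $L^2$, the norm in {\bf (M)} is $O(K\ell r^{-m})$. It tends to $0$ by \eqref{rl}.
\end{proof}

A regularized equation need not satisfy {\bf (M)} below the scale of regularization. This is the reason for the additional noise $\sqrt\eps\,\tilde W$. For $\ell,\eps\in(0,1]$, put
\begin{equation}\label{Q}
\tau=\begin{cases}\ell^{2\theta_1},&\eps\le\ell^{2-\theta-\theta_1},\\ \ell^{2\theta},&\eps>\ell^{2-\theta-\theta_1},\end{cases}\qquad Q=P^{\ell\vee\eps,\eps}_{t,t+\tau}.
\end{equation}
Since $\tau\le\ell^{2\theta}\le(\ell\vee\eps)^{2-2\alpha}$, Lemma \ref{Lshort} applies to $Q$.

\begin{lem}\label{Lvis}
For $K\ge1$ and $p\in[4,\infty)$, we have $\|1_{B_{R+4}}\D_yQS_{\ell/K}\|_{L^p\to L^p}\to0$ as $\ell\to0$, uniformly in $\eps\in(0,1]$, $t\le T-\tau$ and $|y|\le\ell$.
\end{lem}

\begin{proof}
In the first case of \eqref{Q} we have $\eps\le\ell$. Duhamel's formula and Lemma \ref{Lshort}(3) give
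$$\|(Q-P^{\ell,0}_{t,t+\tau})S_{\ell/K}\|_{L^2\to L^2}\preceq\eps\tau K^2\ell^{-2}\le K^2\ell^{\theta_1-\theta},$$
and {\bf (M)} applies to $P^{\ell,0}_{t,t+\tau}$. In the second case, Lemma \ref{Lshort}(3) with $j=1$ and then $j=0$ gives $\eps\tau\|\nn Qg\|_2^2\preceq\|g\|_2^2$. Hence $\|\D_yQ\|_{L^2\to L^2}\preceq\ell(\eps\tau)^{-1/2}\le\ell^{(\theta_1-\theta)/2}$. All these operators are bounded on $L^\infty$, so interpolation finishes the proof.
\end{proof}

\subsection{A priori estimates}

Write $X^\eps=X^{\eps,\eps}$ and $P^\eps=P^{\eps,\eps}$. Let $f$ be measurable, and smooth in $x$ with all derivatives bounded on $[0,T]\times\R^d$. The function
$$u^\eps_t=\int_t^TP^\eps_{t,s}f_s\dd s$$
solves $(\partial_t+\sL^\eps_t+\frac\eps2\Delta)u^\eps=-f$ with $u^\eps_T=0$. Put $\|f\|_{(\beta)}=\sup_{t\le T}\|f_t\|_{C^\beta(\R^d)}$.

\begin{thm}\label{Tsch}
There are $\kappa,C>0$, independent of $\eps\in(0,1]$ and of $f$, such that
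$$\sup_{t\le T}\|u^\eps_t\|_{C^{1+\kappa/2}(B_{R+2})}\le C\|f\|_{(\beta)}.$$
\end{thm}

\begin{proof}
Let $\|f\|_{(\beta)}=1$ and $u=u^\eps$, so that $|u|\le T$. By \eqref{par} we may choose $\kappa\in(0,\frac12)$ with
$$1+2\kappa\le(\alpha+\theta)\wedge(\beta+2\theta).$$
Let $p\ge4\vee\frac{2d}\kappa$, and let $\mathbf B$ be the Besov space $B^{1+\kappa}_{p,\infty}(\R^d)$. Let $\mathbf B(B_r)$ be the space of restrictions to $B_r$, with the quotient norm. We use two standard facts \cite[Chapters 2 and 4]{Tr}:
\begin{gather}
\|v\|_{C^{1+\kappa/2}}+\sup_y|y|^{-\kappa}\|\D_y\nn v\|_p\preceq\|v\|_{\mathbf B},\label{B1}\\
\|v\|_{\mathbf B(B_r)}\preceq\|v\|_{L^p(B_r)}+\sup_{|y|\le1}|y|^{-1-\kappa}\|\D_y^2v\|_{L^p(B_r)}.\label{B2}
\end{gather}
By scaling, \eqref{B2} is uniform in $r\in[R+2,R+3]$. Put $U(r)=\sup_t\|u_t\|_{\mathbf B(B_r)}$, which is finite for fixed $\eps$.

Let $R+2\le R_1<R_2\le R+3$ and $U=U(R_2)$. Let $\ell=|y|$ satisfy $\ell^{\theta/2}\le(R_2-R_1)/4$, and take $\tau,Q$ from \eqref{Q}. Then
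$$u_t=P^\eps_{t,t+\tau}u_{t+\tau}+F,\qquad F=\int_t^{(t+\tau)\wedge T}P^\eps_{t,s}f_s\dd s,$$
where the first term is absent if $t+\tau>T$.

\smallskip\noindent{\bf (1)} By Lemma \ref{Lshort}(2), for $s\le(t+\tau)\wedge T$,
\begin{equation}\label{cmp}
\E|X^\eps_{t,s}(x)-X^{\ell\vee\eps,\eps}_{t,s}(x)|\preceq\ell^{\alpha+\theta}\le\ell^{1+2\kappa}.
\end{equation}
With Lemma \ref{Lshort}(1), this gives $\E|X^\eps_{t,s}(x+y)-X^\eps_{t,s}(x)|\preceq\ell$. Hence $|\D_y^2F|\preceq\tau\ell^\beta\le\ell^{1+2\kappa}$.

\smallskip\noindent{\bf (2)} Let $v$ agree with $u_{t+\tau}$ on $B_{R_2}$ and satisfy $\|v\|_{\mathbf B}\le2U$. Put $g=\nn v$. A point of $B_{R_1+2\ell}$ is at distance at least $\ell^{\theta/2}$ from $B_{R_2}^c$. So the process started there leaves $B_{R_2}$ within time $\tau\le\ell^{2\theta}$ with probability $O(\ell^2)$. By \eqref{B1} and \eqref{cmp},
$$|P^\eps_{t,t+\tau}u_{t+\tau}-Qv|\preceq(1+U)\ell^{1+2\kappa}\quad\text{on }B_{R_1+2\ell}.$$
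By Lemma \ref{Lshort}(1), $|\nn Qv-Qg|\preceq U\ell^{\alpha+\theta-1}\le U\ell^{2\kappa}$. Since $\D_y^2Qv(x)=\int_0^1y\cdot\D_y\nn Qv(x+sy)\dd s$, we obtain
\begin{equation}\label{st2}
\|\D_y^2u_t\|_{L^p(B_{R_1})}\preceq(1+U)\ell^{1+2\kappa}+\ell\|\D_yQg\|_{L^p(B_{R+4})}.
\end{equation}

\smallskip\noindent{\bf (3)} For $K\ge1$, put $g'=g-S_{K\ell}g$ and split
$$g=S_{K\ell}g+(g'-S_{\ell/K}g')+S_{\ell/K}g'.$$
By \eqref{B1},
$$\|\nn S_{K\ell}g\|_p\preceq U(K\ell)^{\kappa-1},\qquad\|g'-S_{\ell/K}g'\|_p\preceq U(\ell/K)^\kappa,\qquad\|g'\|_p\preceq U(K\ell)^\kappa .$$
Apply Lemma \ref{Lshort}(4) to the first two parts of $g$, and Lemma \ref{Lvis} to the third. This gives
$$\|\D_yQg\|_{L^p(B_{R+4})}\preceq U\ell^\kappa\big\{K^{\kappa-1}+K^{-\kappa}+o_K(1)\big\},$$
where $o_K(1)\to0$ as $\ell\to0$ for fixed $K$.

Let $\eta>0$. Choose $K$ large and then $\ell_0$ small. By \eqref{st2},
$$\ell^{-1-\kappa}\|\D_y^2u_t\|_{L^p(B_{R_1})}\le\eta U+C\qquad\text{if }\ \ell\le\ell_0\wedge\Big(\frac{R_2-R_1}4\Big)^{2/\theta}.$$
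For larger $\ell$ we use $|u|\le T$. With $\eta$ small, \eqref{B2} yields
$$U(R_1)\le\tfrac12U(R_2)+C(R_2-R_1)^{-4/\theta}.$$
Iterate this along the radii $R+3-\gamma^j$, $j\ge0$, where $\gamma\in(0,1)$ satisfies $\gamma^{-4/\theta}<2$. Since $U(R+3)<\infty$, we get $U(R+2)\le C$. The result follows from \eqref{B1}.
\end{proof}

\subsection{The limit equation}

The limit of $u^\eps$ need not be twice differentiable, so It\^o's formula is not available. The Lipschitz bound is enough to replace it.

\begin{cor}\label{Clim}
There is a continuous function $u$ on $[0,T]\times\bar B_{R+1}$ with $|u_t(x)-u_t(y)|\le C\|f\|_{(\beta)}|x-y|$ and with the following property. If $X$ is any weak solution of the original equation, and $\zeta\le T$ is a stopping time up to which $X$ stays in $\bar B_R$, then
$$u_{t\wedge\zeta}(X_{t\wedge\zeta})+\int_0^{t\wedge\zeta}f_s(X_s)\dd s$$
is a martingale.
\end{cor}

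\begin{proof}
By the Markov property,
\begin{equation}\label{dpp}
u^\eps_t(x)=\E\Big[u^\eps_{t+h}(X^\eps_{t,t+h}(x))+\int_t^{t+h}f_s(X^\eps_{t,s}(x))\dd s\Big].
\end{equation}
With Theorem \ref{Tsch}, this gives $|u^\eps_t-u^\eps_{t+h}|\preceq\sqrt h$ on $\bar B_{R+1}$. So along some sequence $\eps\to0$, the functions $u^\eps$ converge uniformly on $[0,T]\times\bar B_{R+1}$ to a function $u$ with the stated Lipschitz bound.

Stop $X$ when it leaves $B_{R+1}$. Given a small $h$, define $\ell$ by $h=\ell^{2-2\alpha}$. Since $\alpha>\frac12$, we have $\ell=o(h)$. We work conditionally on $\mathscr F_t$, on the event $\{\zeta>t\}$, and take $\eps\le\ell^2$. Outside an event of probability $O(h^2)$, both $X$ and $X^\eps_{t,\cdot}(X_t)$ stay in $B_{R+1}$ during $[t,t+h]$. By Lemma \ref{Lshort}(2), until they exit, both are within $C\ell^\alpha\sqrt h=C\ell$ of $X^{\ell,0}_{t,\cdot}(X_t)$ in $L^2(\PP)$. Use \eqref{dpp} and Theorem \ref{Tsch}, and let $\eps\to0$. We find, on $\{\zeta>t\}$,
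$$\Big|\E\Big[u_{t+h}(X_{t+h})+\int_t^{t+h}f_s(X_s)\dd s\,\Big|\,\mathscr F_t\Big]-u_t(X_t)\Big|\le C_f(\ell+h^2)=o(h).$$
Take $h=2^{-n}T$, sum over the grid points before $\zeta$, and let $n\to\infty$. Continuity and bounded convergence give the martingale property.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
The coefficients are locally bounded and continuous in $x$, so weak solutions exist up to explosion. By the Yamada--Watanabe principle \cite{IW}, assertion (1) reduces to pathwise uniqueness.

Let $X,X'$ be two solutions with the same Brownian motion, starting from $x,y\in B_R$. Let $\zeta$ be the minimum of $T$ and their exit times from $B_R$, and put $\xi_t=|X_{t\wedge\zeta}-X'_{t\wedge\zeta}|$. With the cut-off drift of Section 3, write
\begin{equation}\label{dec}
b=S_{2^{-j_0}}b+\sum_{j\ge j_0}f^j,\qquad f^j=(S_{2^{-j-1}}-S_{2^{-j}})b .
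\end{equation}
Then $\|\nn f^j\|_\infty\preceq2^{j(1-\alpha)}$ and $\|f^j\|_{(\beta)}\preceq2^{j(\beta-\alpha)}$. Let $u^j$ be given by Corollary \ref{Clim} for the components of $f^j$. Lemma \ref{Lmart} applies componentwise to
$$w_t=u^j_{t\wedge\zeta}(X_{t\wedge\zeta})-u^j_{t\wedge\zeta}(X'_{t\wedge\zeta}),\qquad A^j_t=\int_0^{t\wedge\zeta}\{f^j_s(X_s)-f^j_s(X'_s)\}\dd s,$$
with $F_j=C2^{j(1-\alpha)}$ and $G_j=C2^{j(\beta-\alpha)}$. By \eqref{par}, $1+\beta<2\alpha$. So both $\sum_jG_j$ and $\sum_j\sqrt{F_jG_j}$ converge. For $j_0$ large, depending on $q$, we get
$$\sum_{j\ge j_0}\pn{(A^j)_t^*}{q}\le\tfrac12\pn{\xi_t^*}{q}+C\Big(\int_0^t\pn{\xi_s}{q}^2\dd s\Big)^{1/2}.$$
The first term in \eqref{dec} is Lipschitz and $\xi$ is bounded. So the equation and the BDG inequality give
\begin{equation}\label{gr}
\pn{\xi_t^*}{q}^2\preceq|x-y|^2+\int_0^t\Big\{\pn{\xi_s}{q}^2+\pn{1_{\{s<\zeta\}}(\sigma_s(X_s)-\sigma_s(X'_s))}{q}^2\Big\}\dd s .
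\end{equation}
Take $q=2$ and $x=y$. By Jensen's inequality, $z(t)=\E(\xi_t^*)^2$ satisfies $z(t)\preceq\int_0^t\{z+\rho_n(z)\}\dd s$ for $n>T\vee R$. Since $\rho_n$ is concave, $z\preceq\rho_n(z)$ on bounded sets. Bihari's inequality gives $z=0$. As $T$ and $R$ are arbitrary, this proves (1). If $\sigma$ is locally Lipschitz, (2) follows from \eqref{gr} and Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Periodic coefficients need no cut-off, and for periodic $f$ the bound of Theorem \ref{Tsch} holds on all of $\R^d$. Fix $s<T$ and write $X_t(x)=X^\eps_{s,t}(x)$ and $J_t=\nn X_t$. All estimates below are uniform in $\eps$ and $s$. Decompose $b^\eps$, which is bounded in $C^\alpha$, as in \eqref{dec}. Let $u^j$ be the function of Theorem \ref{Tsch} for $f^j$. Differentiation in $x$ shows that
\begin{equation}\label{Jm}
\nn u^j_t(X_t(x))J_t(x)+\int_s^t\nn f^j_r(X_r(x))J_r(x)\dd r
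\end{equation}
is a martingale. Apply Lemma \ref{Lmart} with $\xi=\|J\|$ and the same $F_j,G_j$ as before. The argument for \eqref{gr} gives $\pn{J_T^*(x)}{q}\preceq1$. With this bound, the same decomposition gives, for any $j_0$ and $h\le1\wedge(T-s)$,
$$\Big\|\sup_{t\in[s,s+h]}\|J_t(x)-\mathrm{Id}\|\Big\|_{L^q(\PP)}\preceq2^{j_0(1-\alpha)}h+\sqrt h+2^{j_0(\beta-\alpha)}.$$
For $2^{j_0}\asymp h^{-1}$ this is $O(h^{c})$, with $c>0$ independent of $q$.

Choose $\nu\in(0,\gamma\wedge\frac\kappa2]$ with $1+\nu+\beta<2\alpha$. Apply Lemma \ref{Lmart} to the difference of the martingales \eqref{Jm} at $x$ and $y$, with
$$\xi=\|J(x)-J(y)\|+|X(x)-X(y)|^\nu\|J(y)\|,\qquad F_j=C2^{j(1+\nu-\alpha)},\qquad G_j=C2^{j(\beta-\alpha)}.$$
As before, we obtain $\pn{(J(x)-J(y))^*_T}{q}\preceq|x-y|^\nu$. Take the geometric mean of the last two bounds and use Kolmogorov's criterion and periodicity. For large $q$,
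\begin{equation}\label{kol}
\Big\|\sup_{t\in[s,s+h]}\|J_t-\mathrm{Id}\|_{C^{\nu/4}}\Big\|_{L^q(\PP)}\preceq h^{c/2},\qquad\Big\|\sup_{t\in[s,T]}\|J_t\|_{C^{\nu/4}}\Big\|_{L^q(\PP)}\preceq1 .
\end{equation}
The preceding proof gives pathwise uniqueness from any initial time. By the criterion of Gy\"ongy and Krylov \cite{GK}, $X^\eps_{s,\cdot}(x)$ therefore converges in probability to the solution $X_{s,\cdot}(x)$ as $\eps\to0$. By \eqref{kol} the convergence holds in $C([s,T];C^1)$, and the limit satisfies \eqref{kol}.

Finally, cut $[0,T]$ into intervals $[s,s+h]$. Outside an event of probability $O(h^{cq/2-1})$, we have $\|\nn X_{s,t}-\mathrm{Id}\|_\infty\le\frac12$ on all of them. Then every $X_{0,t}$ with $t\le T$ is a finite composition of $C^1$-diffeomorphisms. Take $q>2/c$ and let $h\to0$.
\end{proof}

For Theorem \ref{T4} we use the notation of Subsection \ref{Sgeo}. We consider \eqref{hor} with $h^1=h$ and $h^i=0$ for $i\ge2$. Put
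$$\lambda_n=2^{-n},\qquad\ell_n=2^{-(m+4)n(n+1)/2},\qquad T_n=\lambda_n^{4m+14},\qquad t_n=\sum_{j>n}(T_j+\lambda_j).$$
Call a pair $(x,y)$ \emph{$n$-separated} if $|\omega_x(y-x)|\ge\ell_n$ and $|y-x|\le\ell_{n-1}$. Let $\cO'$ be the ball about $x_0$ with half the radius of $\cO$.

\begin{lem}\label{Lamp}
Let $\alpha<1-\frac1m$. For large $n$ there is a random function $h$ on $[t_n,t_{n-1})\times\R^d$ with the following properties. It is independent of $W$, takes finitely many values, is Lipschitz in $x$, and satisfies $\|h_t\|_{C^\alpha}\le1$. If $X,X'$ solve \eqref{hor} from an $n$-separated pair $(x,y)$ at time $t_n$, with $x\in\cO'$, then $(X_{t_{n-1}},X'_{t_{n-1}})$ is $(n-1)$-separated with probability at least $1-C\lambda_n^{1/(4m)}$.
\end{lem}

\begin{proof}
Drop the index $n$, and put $K=\lambda^{-m-4}$ and $A=\lambda^{-2m-6}$. Then $\ell_{n-1}=K\ell$ and $A\sqrt T=\lambda$. For large $n$, any fixed positive power of $\ell$ is smaller than any fixed power of $\lambda$.

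\smallskip\noindent{\bf (1)} \emph{The drift.} Cut $[t_n,t_n+T]$ into $N=\lceil T/(c_2\ell^{2/m})\rceil$ blocks $[s_j,s_{j+1})$, $0\le j<N$, of length $\tau=T/N$. Here $c_2$ is a small constant. Let $\psi_j$ be independent copies of the function in Lemma \ref{Lbump}. Let $N^*$ be independent of them and uniform on $\{0,\dots,N-1\}$. Define
$$h=\varkappa\psi_j\ \text{ on }[s_j,s_{j+1})\ \text{ for }j<N^*,\qquad\varkappa=\frac{A\ell}{\tau\sqrt N}\asymp\frac{A}{\sqrt T}\,\ell^{1-1/m},$$
and $h=0$ on the rest of $[t_n,t_{n-1})$. By \eqref{psi1}, $\|h_t\|_{C^\alpha}\preceq\varkappa\ell^{-\alpha}$. This tends to $0$ because $\alpha<1-\frac1m$. Put
$$\Delta_t=X'_t-X_t,\qquad F_t=\int_{t_n}^t\{h_s(X'_s)-h_s(X_s)\}\dd s .$$
In steps (2) and (3), $N^*$ is fixed, and we also allow the value $N^*=N$.

\smallskip\noindent{\bf (2)} \emph{The forcing $F$ is close to a martingale.} Let $\cG_j$ be generated by $W$ up to time $s_j$ and by $\psi_0,\dots,\psi_{j-1}$. For $j<N^*$, write $F_{s_{j+1}}-F_{s_j}=\varkappa\tau D_j$. Then $|D_j|\preceq1$. Condition on $\cG_j$ and $\psi_j$. By Girsanov's theorem and Pinsker's inequality, the law of $X$ on the block is within $C\varkappa\sqrt\tau$, in total variation, of the law of the diffusion with $h=0$. The latter does not depend on $\psi_j$. The same holds for $X'$. Since $\E\psi_j=0$,
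$$|\E[D_j|\cG_j]|\preceq\varkappa\sqrt\tau .$$
The martingale $M_j=\sum_{i<j}(D_i-\E[D_i|\cG_i])$ has bounded increments. Since $\varkappa\sqrt T\le\lambda$,
\begin{equation}\label{FM}
F_{s_j}=A\ell\big\{M_j/\sqrt N+O(\lambda)\big\}\quad(j\le N^*),\qquad\pn{\textstyle\sup_t|F_t|}{2}\preceq A\ell .
\end{equation}
Let $\mathcal S_j\in\cG_j$ be the event that $(X_{s_j},X'_{s_j})$ satisfies \eqref{psi2}. By It\^o's formula and \eqref{psi1}, for $s$ in the block, $\psi_j(s,X_s)-\psi_j(s_j,X_{s_j})$ has conditional $L^2$-norm $O(\sqrt{c_2})$. The same holds for $X'$. Choose $c_2$ so that these norms are at most $\frac14$. Then Lemma \ref{Lbump} gives $\E[D_j^2|\cG_j]\ge\frac14$ on $\mathcal S_j$. So, for large $n$,
\begin{equation}\label{var}
\E[(M_{j+1}-M_j)^2|\cG_j]\ge\tfrac15\quad\text{on }\mathcal S_j .
\end{equation}

\smallskip\noindent{\bf (3)} \emph{The difference grows only along $V_1$.} Let $R_t=\Delta_t-(y-x)-F_tV_1(X_t)$. In the equation for $\Delta$, the term $V_1(X)\dd F$ is cancelled by the product rule. So $R$ is an It\^o process that starts from $0$ and has coefficients $O(|\Delta|+|F|)$. By the BDG and Gronwall inequalities, \eqref{FM} and $K\le A$,
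$$\Big\|\sup_{t\le t_n+T}|R_t|\Big\|_{L^2(\PP)}\preceq\sqrt TA\ell=\lambda\ell .$$
While $X$ is in $\cO$ we have $\omega(V_1)=0$, and so
$$|\omega_{X_t}(\Delta_t)-\omega_x(y-x)|\preceq|R_t|+K\ell|X_t-x| .$$
The supremum of the right side over $[t_n,t_n+T]$ has mean $O(\lambda\ell)$. Hence, outside an event of probability $O(\lambda)$, the following hold on this interval:
\begin{equation}\label{good}
X_t\in\cO,\qquad|\omega_{X_t}(\Delta_t)|\ge\ell/2,\qquad|R_t|\le\ell,\qquad|F_t|\le A\ell/\lambda .
\end{equation}
They imply $|\Delta_t|\preceq A\ell/\lambda$. Thus $|\Delta_t|\le\ell^{2/3}$, and all the events $\mathcal S_j$ occur.

\smallskip\noindent{\bf (4)} \emph{The forcing is not small.} Consider the system with $N^*=N$. It agrees with the actual one up to time $s_{N^*}$. Let $H=C_0\lambda\sqrt N$ with a large constant $C_0$. For large $n$, $H$ exceeds all increments of $M$. Let $\varphi$ be the convex function with $\varphi(0)=\varphi'(0)=0$ and $\varphi''=1_{[-2H,2H]}$. By \eqref{var},
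$$\frac1{10}\sum_{j<N}\PP(\mathcal S_j\cap\{|M_j|\le H\})\le\E\varphi(M_N)\le2H\,\E|M_N|\preceq\lambda N .$$
Together with step (3), this gives $\PP(|M_{N^*}|\le H)\preceq\lambda$ for the uniform variable $N^*$.

Let $\bar t=t_n+T$. By \eqref{FM} and \eqref{good}, outside an event of probability $O(\lambda)$ the actual system satisfies $X_{\bar t}\in\cO$ and
\begin{equation}\label{end1}
|\Delta_{\bar t}-F_{\bar t}V_1(X_{\bar t})|\le2K\ell,\qquad\lambda A\ell\le|F_{\bar t}|\le A\ell/\lambda .
\end{equation}

\smallskip\noindent{\bf (5)} \emph{Rotation.} On $[\bar t,t_{n-1}]$, which has length $\lambda$, both solutions are moved by a copy $\Phi$ of $\Phi_\lambda$ that is independent of the past. Outside an event of probability $O(\lambda)$,
$$\|\nn\Phi(X_{\bar t})\|\le2,\qquad|\Delta_{t_{n-1}}-\nn\Phi(X_{\bar t})\Delta_{\bar t}|\le|\Delta_{\bar t}|^2/\lambda\le\ell .$$
Combine this with \eqref{end1} and Lemma \ref{Lrot}. Outside an event of probability $O(\lambda^{1/(4m)})$, and for large $n$,
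$$|\omega_{X_{t_{n-1}}}(\Delta_{t_{n-1}})|\ge\lambda^{m+1}A\ell-CK\ell=(\lambda^{-1}-C)K\ell\ge\ell_{n-1},$$
$$|\Delta_{t_{n-1}}|\le C\lambda^{-2m-7}\ell\le2^{-m-4}\lambda^{-2m-8}\ell=\ell_{n-2}.$$
So the pair is $(n-1)$-separated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $n_0$ be large. On the intervals $[t_n,t_{n-1})$ with $n>n_0$, let $h$ be given by independent choices from Lemma \ref{Lamp}. Let $h=0$ at all other times. For $n>n_0$, let $X^n,X'^n$ be the solutions that start at time $t_n$ from $x_0$ and from $x_0+\ell_nY_d(x_0)$, extended as constants to $[0,t_n]$. They are well defined because $h$ is Lipschitz in $x$ after time $t_n$. The initial pair is $n$-separated.

The coefficients are bounded, so $X^n$ leaves $\cO'$ before time $t_{n_0}$ with probability $O(t_{n_0})$. Apply Lemma \ref{Lamp} successively for $n,n-1,\dots,n_0+1$. Since $\sum_j\lambda_j^{1/(4m)}<\infty$, we can fix $n_0$ so that $(X^n_{t_{n_0}},X'^n_{t_{n_0}})$ is $n_0$-separated with probability at least $\frac12$ for every $n>n_0$. Put $c=\ell_{n_0}/\|\omega\|_\infty$. By Fatou's lemma, there is a realization of $h$ for which
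$$\limsup_{n\to\infty}\PP\big(|X^n_{t_{n_0}}-X'^n_{t_{n_0}}|\ge c\ \big|\ h\big)\ge\tfrac12 .$$

Fix this deterministic $h$, and pass to a subsequence along which the upper limit is attained. The laws of $(X^n,X'^n,W)$ are tight, and the coefficients are bounded and uniformly continuous in $x$. So any limit point $(X,X',W)$ consists of two solutions of \eqref{hor} from $x_0$, driven by one Brownian motion with respect to a common filtration. They satisfy
$$\PP(|X_{t_{n_0}}-X'_{t_{n_0}}|\ge c)\ge\tfrac12 .$$
Thus pathwise uniqueness fails. Since $t_{n_0}$ may be taken arbitrarily small, this also justifies Remark 1.3(1).

By Girsanov's theorem, \eqref{hor} has a weak solution, and it is unique in law. Uniqueness in law and the existence of a strong solution together imply pathwise uniqueness \cite{Ch}. Hence there is no strong solution.
\end{proof}

\end{document}
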